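\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Kur}{Kur}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Kuranishi spaces under crepant transformations]{Kuranishi spaces under crepant birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

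\begin{document}

\begin{abstract}
C.-L. Wang conjectured that $K$-equivalent smooth projective varieties have canonically isomorphic local moduli spaces. For crepant resolutions of a common variety, and for varieties with semiample canonical class, we prove this in all dimensions, including the non-reduced structure. Together with abundance, this settles the conjecture for smooth minimal models. The main step is a Bogomolov--Tian--Todorov theorem for Calabi--Yau manifolds that are projective over an affine space. For an arbitrary $K$-equivalence, we prove the conjecture to first order.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivations}

Let $X$ be a smooth complex projective variety and let $\Kur(X)$ be its Kuranishi space, regarded as a germ of a possibly non-reduced analytic space. From dimension three on, a birational class may contain many minimal models. Any two of them are $K$-equivalent, and one expects $K$-equivalent varieties to share most of their invariants. The third of Wang's four conjectures on $K$-equivalence concerns deformations.

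\begin{conjecture}[\cite{Wan02}, Conjecture III]\label{conj}
$K$-equivalent smooth projective varieties have canonically isomorphic local moduli spaces.
\end{conjecture}

This paper proves Conjecture \ref{conj} for minimal models and for crepant resolutions. We have two reasons for being interested in it.

The first comes from classification. In dimension two, one studies the moduli of a non-ruled birational class by deforming its unique minimal model. To do the same in higher dimensions, one has to know that the answer does not depend on the model. For threefolds this is a theorem of Koll\'ar and Mori \cite{KM92}, which rests on the explicit structure of threefold flops.

The second comes from the other conjectures on $K$-equivalence. Ruan's crepant transformation conjecture compares the K\"ahler moduli of $K$-equivalent varieties, and Conjecture \ref{conj} is the corresponding statement for complex moduli. Kawamata's conjecture \cite{Kaw02} predicts that the derived categories are equivalent, which would identify their noncommutative deformations.

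Much of the difficulty lies in the nilpotents. Kuranishi spaces of minimal models can be everywhere non-reduced \cite{Cat89} and can have essentially arbitrary singularities \cite{Vak06}. The minimal model program applies to families over a smooth curve, and such families do not detect nilpotents.

\subsection{Set-up}\label{sec:set-up}

Let $\phi:X\dashrightarrow X'$ be a birational map of smooth projective varieties. Let $U$ be the largest open set on which $\phi$ is an isomorphism; we regard it as a subset of both $X$ and $X'$. Choose a resolution of the graph
\[
\begin{tikzcd}
 & Y \arrow[dl,"p"'] \arrow[dr,"q"] & \\
X \arrow[rr,dashed,"\phi"] && X'
\end{tikzcd}
\]
which is an isomorphism over $U$. The map $\phi$ is a \emph{$K$-equivalence} if
\[
K_Y-p^*K_X=K_Y-q^*K_{X'}.
\]
Then $p$ and $q$ have the same exceptional divisors, so the complement of $U$ has codimension at least two in $X$ and in $X'$.

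For a local Artin $\C$-algebra $A$, let $\Def_X(A)$ be the groupoid of deformations of $X$ over $A$. The restriction functors
\begin{equation}\label{eq:restriction}
\Def_X(A)\longrightarrow \Def_U(A)\longleftarrow \Def_{X'}(A)
\end{equation}
are fully faithful by Lemma \ref{lem:hartogs}. This gives a precise meaning to the word ``canonically'' in Conjecture \ref{conj}.

\begin{definition}
We say that $\phi$ \emph{identifies deformations} if, for every $A$, the two functors in \eqref{eq:restriction} have the same essential image.
\end{definition}

In this situation there is an equivalence $\Def_X\simeq\Def_{X'}$ over $\Def_U$. It is unique up to a unique isomorphism, and it commutes with base change. We treat two classes of $K$-equivalences:
\begin{enumerate}
\item There are birational morphisms $f:X\to S$ and $f':X'\to S$ to a normal projective variety such that $f=f'\circ\phi$ and $K_X$ is numerically trivial over $S$.
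\item The canonical class $K_X$ is semiample.
\end{enumerate}
In both cases $\phi$ is a composition of flops, but the intermediate varieties may be singular. We do not require the deformations to preserve a polarization.

\subsection{Results}

\subsubsection{Case (1)}

\begin{theorem}[=Theorem \ref{thm:birational}]\label{thm:intro-1}
In Case (1), the map $\phi$ identifies deformations.
\end{theorem}

This covers every flop between smooth projective varieties, any two projective crepant resolutions of a projective variety, and every $K$-equivalence between weak Fano manifolds.

\subsubsection{Case (2)}

\begin{theorem}[=Theorem \ref{thm:semiample}]\label{thm:intro-2}
In Case (2), the map $\phi$ identifies deformations.
\end{theorem}

A birational map between smooth projective varieties with nef canonical classes is a $K$-equivalence, by the negativity lemma. The abundance theorem of the recent preprint \cite{OAI26} states that a nef log canonical divisor on a projective log canonical pair with rational boundary is semiample. Hence we have the following.

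\begin{corollary}\label{cor:minimal}
Every birational map between smooth projective minimal models identifies deformations.
\end{corollary}

\begin{remark}
This is our only use of \cite{OAI26}. It is not needed if $X$ is of general type or if $K_X$ is numerically trivial, because semiampleness is classical in these cases.
\end{remark}

\subsubsection{Kuranishi families}

The infinitesimal statements have the following analytic consequence.

\begin{theorem}[=Theorem \ref{thm:kuranishi}]
In Cases (1) and (2), there is an isomorphism of analytic germs $\Kur(X)\cong\Kur(X')$ such that corresponding fibers of the Kuranishi families are related by crepant bimeromorphic maps.
\end{theorem}

\subsubsection{The main ingredient}

The space $\Kur(X)$ is singular in general. However, in both cases $X$ and $X'$ map to a common variety $S$, and the obstructions disappear after we restrict to an affine open subset of $S$.

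\begin{theorem}[=Theorem \ref{thm:btt}]\label{thm:intro-btt}
Let $X$ be a smooth variety with torsion canonical bundle, and let $g:X\to\mathbb A^m$ be a projective morphism. Then the deformations of the pair $(X,g)$ are unobstructed.
\end{theorem}

Nothing is assumed about the fibers or the image of $g$. The proof uses the potential $\sum y_ig_i$ on $X\times\mathbb A^m$ and Saito's strictness theorem. It follows that, locally over $S$, an infinitesimal deformation of $X$ is induced from a formal family over a smooth base. Along each line in that base we can perform the flops one at a time.

\subsubsection{Arbitrary $K$-equivalences}

We do not prove Conjecture \ref{conj} for an arbitrary $K$-equivalence. In that generality we obtain only the first-order statement.

\begin{proposition}[=Proposition \ref{prop:first-order}]
For every $K$-equivalence, $H^1(X,T_X)$ and $H^1(X',T_{X'})$ coincide as subspaces of $H^1(U,T_U)$.
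\end{proposition}

\subsection{Connection to other works}

\subsubsection{Known cases}
Besides threefolds \cite[\S\S11--12]{KM92}, Conjecture \ref{conj} is known for hyperk\"ahler manifolds by work of Huybrechts \cite{Huy97, Huy99}. If the complement of $U$ has codimension at least three on both sides, it follows from a standard depth argument. For Calabi--Yau manifolds the two Kuranishi spaces are smooth of the same dimension, so they are at least abstractly isomorphic. To our knowledge, the conjecture was open for minimal fourfolds of general type.

\subsubsection{Flops in families}
The behavior of flips and flops over a smooth curve has been studied in \cite{KM92} and \cite{dFH11}. The geometric half of Proposition \ref{prop:arc} is an argument of this known type, based on \cite{BCHM10}. The factorization into flops is due to Kawamata \cite{Kaw08}. Proposition \ref{prop:levine} is a form of a theorem of Levine \cite{Lev83}, and we prove it by his method of cyclic covers.

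\subsubsection{Unobstructedness}
For $m=0$, Theorem \ref{thm:intro-btt} is the Bogomolov--Tian--Todorov theorem. For $m=1$, it is close to the theorem of Katzarkov, Kontsevich and Pantev on compactified Landau--Ginzburg models \cite{KKP17}. Deformations of crepant resolutions of isolated singularities were studied by Gross \cite{Gro97} and by Friedman and Laza \cite{FL22}. The passage from degeneration to unobstructedness in a Batalin--Vilkovisky algebra is taken from \cite{BK98, Ter08, KKP08, Iac15}. Our contribution is to choose an algebra for which degeneration is Saito's theorem, and to apply the result to Conjecture \ref{conj}.

\subsection{Future directions}

\subsubsection{Removing the common base}
Suppose that a $K$-equivalence is a composition of flops which are not defined over a common base. Proposition \ref{prop:arc} still compares formal one-parameter deformations, and Proposition \ref{prop:first-order} compares tangent spaces. We do not know how to compare the remaining nilpotents when the intermediate varieties are singular.

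\subsubsection{Singular minimal models}
Theorem \ref{thm:transfer} allows the target $X'$ to be singular, but the source must be smooth. It would be interesting to decide whether two singular minimal models always have the same infinitesimal deformations.

\section{Extending deformations}\label{sec:extension}

We work over $\C$. Artin algebras are local with residue field $\C$. A deformation $X_A$ of a variety $X$ over $A$ is a flat $A$-scheme with an identification of its closed fiber with $X$. It has the same underlying space as $X$, so it can be restricted to any open subset. A \emph{formal deformation} over a complete local ring $(P,\fm)$ is a compatible system of deformations over the rings $P/\fm^{k+1}$.

In this section $X$ is a normal variety and $j:U\hookrightarrow X$ is an open subset whose complement has codimension at least two.

\begin{lemma}\label{lem:hartogs}
For every deformation $X_A$ with restriction $U_A$, we have $\cO_{X_A}=j_*\cO_{U_A}$. Hence $\Def_X(A)\to\Def_U(A)$ is fully faithful. The same holds for normal analytic spaces.
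\end{lemma}

\begin{proof}
By flatness, $\cO_{X_A}$ has a finite filtration with quotients $\cO_X$. By normality, $\cO_X=j_*\cO_U$. The claim follows by induction from the left exactness of $j_*$.
\end{proof}

We say that a deformation of $U$ \emph{extends to $X$} if it lies in the essential image of this functor. By Lemma \ref{lem:hartogs}, local extensions glue, so the condition is local on $X$. It is also a closed condition on the base.

\begin{lemma}\label{lem:closed}
Let $U_A$ be a deformation of $U$. There is an ideal $J\subset A$ such that, for every homomorphism of Artin algebras $A\to B$, the base change $U_B$ extends to $X$ if and only if $JB=0$.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine, since in general we can add the ideals obtained from an affine cover. Let $d:C^0\to C^1$ be the first differential of the \v Cech complex of $\cO_{U_A}$ for a finite affine cover of $U$. The modules $C^i$ are flat over $A$, hence free. The kernel of $d\otimes_A\C$ is $\cO(X)$.

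Write $C^0=E\oplus E'$, where $E$ is a free summand lifting this kernel. Then $d|_{E'}$ is injective modulo the nilpotent ideal $\fm_A$. It is therefore split injective, with free cokernel $N$. Let $e:E\to N$ be induced by $d$, and let $J$ be generated by the matrix entries of $e$. For every $B$, projection to $E\otimes_AB$ gives
\[
H^0(U,\cO_{U_B})\cong\ker(e\otimes_AB).
\]

If $U_B$ extends, then this module surjects onto $\cO(X)=E\otimes_A\C$. Since $\fm_B$ is nilpotent, it is all of $E\otimes_AB$, and so $JB=0$. Conversely, suppose that $JB=0$. Then $H^0(U,\cO_{U_B})$ is free over $B$ with reduction $\cO(X)$, so its spectrum is a deformation $X_B$ of $X$. The natural map $U_B\to X_B|_U$ is a morphism of deformations, hence an isomorphism.
\end{proof}

\begin{corollary}\label{cor:lines}
Let $(U_k)$ be a formal deformation of $U$ over $P=\C[[t_1,\dots,t_r]]$. Suppose that for all $a\in\C^r$ and all $k$, the base change of $U_k$ along
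\[
P/\fm^{k+1}\longrightarrow \C[t]/(t^{k+1}),\qquad t_i\longmapsto a_it,
\]
extends to $X$. Then every $U_k$ extends to $X$.
\end{corollary}

\begin{proof}
Let $J\subset P/\fm^{k+1}$ be the ideal of Lemma \ref{lem:closed}. An element of $J$ is represented by a polynomial $F$ of degree at most $k$ such that $F(a_1t,\dots,a_rt)=0$ for all $a$. Hence $F=0$.
\end{proof}

\section{A relative Bogomolov--Tian--Todorov theorem}\label{sec:btt}

Let $g=(g_1,\dots,g_m):X\to\mathbb A^m$ be a morphism. A deformation of $(X,g)$ over $A$ is a deformation $X_A$ together with lifts of $g_1,\dots,g_m$ to $H^0(X,\cO_{X_A})$.

\begin{theorem}\label{thm:btt}
Suppose that $X$ is smooth, that $\omega_X$ is torsion, and that $g$ is projective. Then for every surjection of Artin algebras $A'\to A$, every deformation of $(X,g)$ over $A$ lifts to $A'$.
\end{theorem}

\subsection{The controlling Lie algebra}

For a differential graded Lie algebra $L$, let
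\[
\MC_L(A)=\{x\in L^1\otimes\fm_A : dx+\tfrac12[x,x]=0\}.
\]
We call $L$ \emph{unobstructed} if $\MC_L$ takes surjections to surjections. For a small extension with kernel $I$, a solution lifts if and only if a class in $H^2(L)\otimes I$ vanishes. This class is functorial in $L$, so we have the following standard fact.

\begin{lemma}\label{lem:injective}
If $L\to M$ is injective on $H^2$ and $M$ is unobstructed, then $L$ is unobstructed.
\end{lemma}

Introduce variables $y_1,\dots,y_m$ and put $W=\sum_iy_ig_i$. Consider the sheaf of differential graded Lie algebras
\[
\mathcal L_g=\Big[\,T_X\xrightarrow{\ [W,-]\ }\bigoplus_i\cO_X\,y_i\,\Big]
\]
in degrees $0$ and $1$. The bracket is given by the Lie bracket of vector fields and by their action on functions.

Over an affine open set, a Maurer--Cartan element $x$ is the same as a lift $W+x$ of $W$. The gauge group acts on such lifts as the automorphism group of the trivial deformation. Deformations of smooth affine varieties are trivial, so this Deligne groupoid is the groupoid of deformations of the pair.

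Fix a finite affine cover of $X$, and let $L_g$ be the Thom--Whitney totalization of the \v Cech diagram of $\mathcal L_g$. For nonnegatively graded Lie algebras, the Deligne groupoid of the totalization is equivalent to the groupoid of descent data \cite{Hin97}. Hence Theorem \ref{thm:btt} follows if $L_g$ is unobstructed.

Choose a finite \'etale cover $\pi:\tilde X\to X$ with $\omega_{\tilde X}$ trivial, and use the induced affine cover of $\tilde X$. The pull-back $L_g\to L_{g\circ\pi}$ is injective on cohomology, because the normalized trace splits it as a map of complexes. By Lemma \ref{lem:injective}, we may assume from now on that $X$ has a nowhere vanishing $n$-form $\Omega$, where $n=\dim X$.

\subsection{The twisted de Rham complex}

Consider the complex
\[
\mathcal K^{-p}=\Omega_X^{n-p}[y_1,\dots,y_m],\qquad\text{with differential}\quad d+\sum_iy_i\,dg_i\wedge.
\]
Give $\Omega_X^{n-p}y^\alpha$ the \emph{weight} $p+|\alpha|$. The operator $d$ lowers the weight by one, and $\sum y_i\,dg_i\wedge$ preserves it. The terms of weight at most $w$ therefore form a subcomplex $F_w\mathcal K$.

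If we read $y_i$ as the $i$-th coordinate vector field of $\mathbb A^m$, then
\[
F_w\mathcal K^{-p}=\Omega_X^{n-p}\otimes g^*F_{w-p}\mathcal D_{\mathbb A^m},
\]
where $F_\bullet\mathcal D$ is the filtration by order. Thus, up to a shift of the filtration, $Rg_*(\mathcal K,F)$ is the direct image of $\omega_X$ as a filtered right $\mathcal D$-module. The sheaves $R^ig_*F_w\mathcal K$ are coherent. Saito's direct image theorem, applied to the constant Hodge module, says the following.

\begin{theorem}[\cite{Sai88}, Th\'eor\`emes 5.3.1 and 5.4.3; see also \cite{Sai90}, \S4]\label{thm:saito}
If $g$ is projective, then the filtered direct image is strict. That is, the maps $R^ig_*F_w\mathcal K\to R^ig_*\mathcal K$ are injective for all $i$ and $w$.
\end{theorem}

Since $\mathbb A^m$ is affine, taking global sections shows that
\begin{equation}\label{eq:strict}
\mathbb H^i(X,F_w\mathcal K)\longrightarrow\mathbb H^i(X,F_{w+1}\mathcal K)\quad\text{is injective for all $i$ and $w$.}
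\end{equation}

\subsection{The Batalin--Vilkovisky algebra}

Let
\[
\mathcal P=\bigoplus_p\Lambda^pT_X[y_1,\dots,y_m].
\]
Give $\Lambda^pT_X\,y^\alpha$ the degree $p+2|\alpha|$ and the weight $p+|\alpha|$. Then $\mathcal P$ is a sheaf of graded commutative algebras. Contraction with $\Omega$ identifies it with the underlying sheaf of $\mathcal K$, where we use the convention $\iota_{\xi\wedge\eta}=\iota_\xi\iota_\eta$. Under this identification:
\begin{itemize}
\item $\sum y_i\,dg_i\wedge$ becomes the derivation $\delta$ of degree $1$ with $\delta(v)=v(W)$ for $v\in T_X$;
\item $d$ becomes the divergence operator $\Delta$, which has degree $-1$ and order at most two.
\end{itemize}
These operators anticommute, they square to zero, and $\Delta(1)=0$. By the Tian--Todorov lemma,
\begin{equation}\label{eq:bracket}
[a,b]=(-1)^{|a|}\big(\Delta(ab)-\Delta(a)b\big)-a\,\Delta(b)
\end{equation}
is the Schouten bracket up to the choice of signs. It lowers the weight by one, $\Delta$ is a derivation of it, and $\delta=[W,-]$. The weight one part of the Lie algebra $(\mathcal P[1],\delta)$ is isomorphic to $\mathcal L_g$, by the map which is $-1$ on $T_X$ and the identity on $\bigoplus\cO_Xy_i$.

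Let $B$ be the direct sum of the Thom--Whitney totalizations of the weight components of $\mathcal P$. It is a commutative differential graded algebra whose differential $D$ is the sum of the Thom--Whitney differential and $\delta$. It inherits $\Delta$ and the bracket \eqref{eq:bracket}. Let $u$ be a variable of degree $2$ and weight $1$, and put $D_u=D+u\Delta$. We obtain three differential graded Lie algebras
\[
M=(B[1],D),\qquad M_+=\big((B[u])[1],D_u\big),\qquad M_\infty=\big((B[u,u^{-1}])[1],D_u\big).
\]

\begin{lemma}\label{lem:degeneration}
The inclusion $M_+\to M_\infty$ is injective on cohomology. The map $M_+\to M$ given by $u=0$ is surjective on cocycles.
\end{lemma}

\begin{proof}
The differential $D_u$ preserves the weight. Setting $u=1$ identifies the weight $w$ part of $(B[u],D_u)$, up to a shift of degree, with the totalization of $F_w\mathcal K$. Multiplication by $u$ corresponds to the inclusion $F_w\mathcal K\subset F_{w+1}\mathcal K$. By \eqref{eq:strict}, multiplication by $u$ is injective on $H^*(M_+)$. This proves the first claim.

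The long exact sequence of $0\to B[u]\xrightarrow{u}B[u]\to B\to0$ now shows that $H^*(M_+)\to H^*(M)$ is surjective. Since $M_+\to M$ is surjective, coboundaries lift as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:btt}}

Let $x\in M_\infty^1\otimes\fm_A$. Then $x/u$ is a nilpotent element of degree zero in $B[u,u^{-1}]\otimes\fm_A$. Since $D$ is a derivation and $\Delta$ has order at most two,
\[
D_u\big(e^{x/u}\big)=u^{-1}\Big(D_ux+\frac12[x,x]\Big)e^{x/u}.
\]
Hence $x\mapsto e^{x/u}-1$ is a bijection, natural in $A$, from $\MC_{M_\infty}(A)$ to the vector space $Z^0(B[u,u^{-1}],D_u)\otimes\fm_A$. So $M_\infty$ is unobstructed. By Lemmas \ref{lem:injective} and \ref{lem:degeneration}, so is $M_+$.

Next we show that $\MC_{M_+}(A)\to\MC_M(A)$ is surjective, by induction on the length of $A$. Let $A\to A/I$ be a small extension and let $x\in\MC_M(A)$. By induction, $x\bmod I$ comes from an element of $\MC_{M_+}(A/I)$. That element lifts to some $\tilde x\in\MC_{M_+}(A)$. The difference between $x$ and the image of $\tilde x$ lies in $Z^1(M)\otimes I$. By Lemma \ref{lem:degeneration}, it is the image of some $z\in Z^1(M_+)\otimes I$. Then $\tilde x+z$ is a Maurer--Cartan element which maps to $x$.

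It follows that $M$ is unobstructed. Finally, $L_g$ is the weight one part of $M$. It is a Lie subalgebra, and it is a direct summand as a complex. By Lemma \ref{lem:injective}, $L_g$ is unobstructed. \qed

\section{Flops in one-parameter families}\label{sec:flops}

\subsection{Factorization}

In this paper a \emph{flop} is a diagram
\[
V\xrightarrow{\ h\ }Z\xleftarrow{\ h^+\ }V^+
\]
of small projective birational morphisms between Gorenstein terminal varieties, with the following property: there is a Cartier divisor $H$ on $V$ such that $-H$ is $h$-ample, and the strict transform of $H$ on $V^+$ is $\Q$-Cartier and $h^+$-ample. Terminal singularities are rational, so $R^ih_*\cO_V=R^ih^+_*\cO_{V^+}=0$ for $i>0$.

\begin{lemma}[cf.\ \cite{Kaw08}]\label{lem:factor}
Let $X$ and $X'$ be projective over a quasi-projective variety $S$, with $X$ smooth and $X'$ normal and $\Q$-factorial. Let $\phi:X\dashrightarrow X'$ be a birational map over $S$ which is an isomorphism in codimension one. If $K_X$ is numerically trivial over $S$, then $\phi$ is a composition of flops over $S$,
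\[
X_i\longrightarrow Z_i\longleftarrow X_{i+1},\qquad 0\le i<N,
\]
where $X_0=X$, $X_N=X'$, and every $X_i$ is $\Q$-factorial.
\end{lemma}

\begin{proof}
Let $H$ be the strict transform of a general very ample divisor $H'$ on $X'$. It is big over $S$, and it moves in a linear system without fixed components. Choose a rational $\epsilon>0$ such that $(X,\epsilon H)$ is klt. The minimal model program with scaling for this pair over $S$ terminates \cite[Corollary 1.4.2]{BCHM10}. Let $X_i$ be its steps and $H_i$ the strict transforms of $H$.

Suppose inductively that $X_i$ is Gorenstein and terminal, that it is isomorphic to $X$ in codimension one, and that $K_{X_i}$ is numerically trivial over $S$. The next extremal ray is then $H_i$-negative. Its contraction $X_i\to Z_i$ is small, because $H_i$ is movable. The Cartier divisor $K_{X_i}$ descends to $Z_i$ by \cite[Theorem 3.25]{KM98}. Hence $Z_i$ and $X_{i+1}$ are Gorenstein and terminal, and the induction continues.

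At the end, $H_N$ is nef over $S$. By the negativity lemma, $H_N$ and $H'$ have the same pull-back to a common resolution. Since $H'$ is ample, $X_N\dashrightarrow X'$ is a morphism. It is small and $X'$ is $\Q$-factorial, so it is an isomorphism.
\end{proof}

\subsection{Formal arcs}

\begin{proposition}\label{prop:arc}
Let $V\to Z\leftarrow V^+$ be a flop, and let $U\subset Z$ be the open set over which both morphisms are isomorphisms. Let $(V_k)$ be a formal deformation of $V$ over $\C[[t]]$. Then $V_k|_U$ extends to $V^+$ for every $k$.
\end{proposition}

By Lemma \ref{lem:hartogs}, the extensions form a formal deformation of $V^+$. So the proposition can be applied repeatedly along a sequence of flops.

\begin{proof}
The statement is local on $Z$, so let $Z=\Spec R$. Fix an order $k_0$.

\smallskip\noindent\emph{Step 1: approximation by an algebraic family.}
Put $L=\cO_V(-H)$. After replacing $H$ by a multiple, we may assume that
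\[
\Sigma=\bigoplus_{j\ge0}H^0(V,L^j)
\]
is generated over $R$ in degree one, and that $H^i(V,L^j)=0$ for $i>0$ and $j\geq0$. Since $H^2(V,\cO_V)=0$, the bundle $L$ lifts to compatible line bundles $L_k$ on the $V_k$. By the vanishing of $H^1$, their section rings $\Sigma_k$ form a compatible system of flat graded deformations of $\Sigma$, and $V_k=\Proj\Sigma_k$.

Write $\Sigma=\C[x][z]/(F)$. Here $x$ and $z$ are finite sets of variables of degrees $0$ and $1$, and $F$ is a row of homogeneous polynomials. Let $G$ be a homogeneous matrix whose columns generate the syzygies of $F$. By flatness, the generators, the equations and the syzygies lift compatibly to all orders.Put $\Lambda=\C[x,t]$ and $\widehat\Lambda=\C[x][[t]]$. We obtain homogeneous matrices $\widehat F$ and $\widehat G$ over $\widehat\Lambda[z]$ with
\[
\widehat F\,\widehat G=0,\qquad \Sigma_k=\widehat\Lambda[z]/(\widehat F,t^{k+1}).
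\]
The first identity is a finite system of polynomial equations in finitely many elements of $\widehat\Lambda$. By Artin--Popescu approximation \cite[Tag 0AH5]{Stacks}, such a system has a solution in the henselization of the pair $(\Lambda,(t))$ which agrees with the given solution modulo $t^{k_0+1}$. So there is an \'etale $\Lambda$-algebra $\Lambda'$ with $\Lambda'/t=\Lambda/t$, and there are homogeneous matrices $F'$ and $G'$ over $\Lambda'[z]$ such that
\[
F'G'=0,\qquad (F',G')\equiv(\widehat F,\widehat G)\pmod{t^{k_0+1}}.
\]

Let $\mathcal V=\Proj\Lambda'[z]/(F')$. It is of finite type over $\C$, and its reduction modulo $t^{k_0+1}$ is $V_{k_0}$. Moreover, $t$ is a nonzerodivisor on $\mathcal V$. Indeed, if $ta=F'b$, then $b\bmod t$ is a syzygy of $F$. Hence $b=G'c+tb'$ for some $c$ and $b'$, and so $a=F'b'$.

\smallskip\noindent\emph{Step 2: modification of the total space.}
Let $\mathcal R=H^0(\mathcal V,\cO_{\mathcal V})$, which is finite over $\Lambda'$. The map $\mathcal R/t\to R$ is injective because $t$ is a nonzerodivisor. It is surjective because the variables $x$ generate $R$. So $Z$ is a Cartier divisor in $\Spec\mathcal R$.

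Since $Z$ is Gorenstein with rational singularities, so is a connected open neighborhood $\mathcal Z$ of $Z$, by Elkik's theorem \cite{Elk78}. In particular, $\mathcal Z$ is a normal quasi-affine variety with canonical singularities \cite[Corollary 5.24]{KM98}.

The morphism $\mathcal V\to\Spec\mathcal R$ is proper, it is its own Stein factorization, and its fibers over $U$ are finite. It is therefore an isomorphism over an open set $\mathcal U\subset\mathcal Z$ containing $U$. Choose an effective Weil divisor $\mathcal H$ on $\mathcal Z$ whose restriction to $\mathcal U$ represents $\cO_{\mathcal V}(-1)$. Take a small $\Q$-factorialization of $\mathcal Z$, and then its log canonical model over $\mathcal Z$ for the strict transform of $\epsilon\mathcal H$, with $0<\epsilon\ll1$. These exist by \cite[Corollary 1.4.3 and Theorem 1.2]{BCHM10}. We obtain a small projective morphism
\[
\mathcal V^+\longrightarrow\mathcal Z
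\]
such that the strict transform of $\mathcal H$ is $\Q$-Cartier and relatively ample. It is an isomorphism over $\mathcal U$, where $\mathcal H$ is Cartier. Since the morphism is small, $\mathcal V^+$ is Gorenstein and canonical, and its canonical bundle is pulled back from $\mathcal Z$.

\smallskip\noindent\emph{Step 3: the central fiber.}
Let $V'\subset\mathcal V^+$ be the Cartier divisor $t=0$. None of its components is exceptional over $\mathcal Z$, so $V'$ is irreducible and contains $U$ as a dense open subset. It is Gorenstein and generically reduced, hence integral. By adjunction, $\omega_{V'}$ is the pull-back of $\omega_Z$.

Let $V''$ be the normalization of $V'$, and let $\nu:V''\to Z$ be the induced morphism. Then
\[
K_{V''}=\nu^*K_Z-C,
\]
where $C\geq0$ is the conductor. Since $Z$ is terminal, $\nu$ has no exceptional divisor. Thus $V'\setminus U$ has codimension at least two, and $V'$ is normal by Serre's criterion.

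So $V'\to Z$ is a small projective morphism from a normal variety on which the strict transform of $H$ is ample. These properties characterize $V^+$. Therefore the reduction of $\mathcal V^+$ modulo $t^{k_0+1}$ is a deformation of $V^+$ which extends $V_{k_0}|_U$.
\end{proof}

\section{Deformations over a common base}\label{sec:common-base}

\begin{definition}
Let $f:X\to S$ be a morphism. A deformation $X_A$ \emph{preserves the base} if $S$ is covered by affine open sets $S_0$ such that every function in $f^*\cO(S_0)$ lifts to $H^0(f^{-1}S_0,\cO_{X_A})$.
\end{definition}

The lifting property passes to principal open subsets of $S_0$, because a lift of a unit is a unit. It holds for every deformation if $R^1f_*\cO_X=0$.

\begin{theorem}\label{thm:transfer}
Let $f:X\to S$ and $f':X'\to S$ be projective morphisms of varieties, with $X$ smooth and $X'$ normal and $\Q$-factorial. Let $\phi:X\dashrightarrow X'$ be a birational map over $S$ which is an isomorphism in codimension one, and let $U$ be the largest open set on which it is an isomorphism. Assume that $\omega_X$ is torsion locally over $S$. If a deformation $X_A$ preserves the base, then $X_A|_U$ extends to $X'$.
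\end{theorem}

\begin{proof}
The conclusion is local on $S$. So we may assume that $S$ is closed in $\mathbb A^m$, that $\omega_X$ is torsion, and that the resulting projective morphism $g:X\to\mathbb A^m$ lifts to $X_A$.

Choose a surjection $P=\C[[t_1,\dots,t_r]]\to A$. It factors through $P/\fm^{k+1}$ for large $k$. By repeated use of Theorem \ref{thm:btt}, the deformation $X_A$ is induced from a formal deformation $\mathfrak X$ of $X$ over $P$. It suffices to show that every truncation of $\mathfrak X|_U$ extends to $X'$. By Corollary \ref{cor:lines}, we may restrict to a line and assume that $P=\C[[t]]$.

Factor $\phi$ into flops by Lemma \ref{lem:factor}, and apply Proposition \ref{prop:arc} to each flop in turn. This produces a formal deformation $\mathfrak X'$ of $X'$. It agrees with $\mathfrak X$ on the open set $U_0\subset U$ where all the flops are isomorphisms. The complement of $U_0$ in $U$ has codimension at least two. By Lemma \ref{lem:hartogs}, $\mathfrak X$ and $\mathfrak X'$ agree on $U$.
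\end{proof}

\begin{remark}
The formal deformation $\mathfrak X$ is chosen only locally over $S$, and different choices need not glue. This causes no difficulty, because Lemma \ref{lem:hartogs} glues the resulting local extensions of $X_A|_U$.
\end{remark}

We now return to the set-up of Section \ref{sec:set-up}.

\begin{theorem}\label{thm:birational}
Let $\phi:X\dashrightarrow X'$ be a $K$-equivalence of smooth projective varieties. Suppose that there are birational morphisms $f:X\to S$ and $f':X'\to S$ to a normal projective variety such that $f=f'\circ\phi$ and $K_X$ is numerically trivial over $S$. Then $\phi$ identifies deformations.
\end{theorem}

\begin{proof}
The divisor $-K_X$ is $f$-nef and $f$-big. By the relative basepoint-free theorem, $\omega_X$ is torsion locally over $S$. By Kawamata--Viehweg vanishing, $R^1f_*\cO_X=0$, so every deformation of $X$ preserves the base. Since $\phi$ is a $K$-equivalence, $K_{X'}$ is also numerically trivial over $S$, and the same statements hold for $X'$. Now apply Theorem \ref{thm:transfer} to $\phi$ and to $\phi^{-1}$.
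\end{proof}

\begin{example}
Suppose that $-K_X$ is nef and big, and let $\phi:X\dashrightarrow X'$ be any $K$-equivalence. Then $-K_{X'}$ is nef and big, and both varieties map to the same anticanonical model. Hence $\phi$ identifies deformations.
\end{example}

\section{Minimal models}\label{sec:minimal}

In Case (2) we take $f$ to be a pluricanonical morphism. The sheaf $R^1f_*\cO_X$ may now be nonzero, so we need another reason for deformations to preserve the base. The following result goes back to Levine \cite{Lev83}. We include a proof because we need arbitrary Artin algebras.

\begin{proposition}\label{prop:levine}
Let $X$ be a smooth projective variety and let $r\geq2$. Suppose that $s\in H^0(X,\omega_X^r)$ has a smooth, possibly empty, divisor of zeros $E$. Then $s$ lifts to $H^0(X,\omega_{X_A/A}^r)$ for every deformation $X_A$.
\end{proposition}

\begin{proof}
Let $A'\to A$ be a small extension with kernel $\C\varepsilon$. Let $X_{A'}$ be a deformation, and let $s_A$ be a lift of $s$ over $A$. On an affine cover of $X$, choose lifts $s_i$ of $s_A$ and write $s_i-s_j=\varepsilon\sigma_{ij}$. We have to show that the class $\sigma\in H^1(X,\omega_X^r)$ vanishes.

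Let $\pi:\tilde X\to X$ be the $\mu_r$-cover defined by $\theta^r=s$, where $\theta$ is the tautological section of $\pi^*\omega_X$. It is smooth and projective of dimension $n=\dim X$. Division by $\theta^{r-1}$ is an isomorphism $\pi^*\omega_X^r\cong\omega_{\tilde X}$. Since $\pi^*$ is injective on cohomology, it suffices to prove the vanishing of
\[
\eta=\pi^*\sigma/\theta^{r-1}\in H^1(\tilde X,\omega_{\tilde X})\subset H^{n+1}(\tilde X,\C).
\]
The group $\mu_r$ acts on $\eta$ by a nontrivial character.

Let $\tilde E=\{\theta=0\}$ and $V=\tilde X\setminus\tilde E$. The kernel of
\[
H^{n+1}(\tilde X,\C)\longrightarrow H^{n+1}(V,\C)
\]
is the image of the Gysin map from $H^{n-1}(\tilde E,\C)$. It consists of $\mu_r$-invariant classes, because $\mu_r$ fixes $\tilde E$. So it suffices to show that $\eta$ vanishes in $H^{n+1}(V,\C)$.

Since $V$ is \'etale over $X$, it has a unique deformation $V_{A'}$ which is \'etale over $X_{A'}$. Each $s_i$ has a unique $r$-th root $\theta_i$ which is a local section of $\Omega^n_{V_{A'}/A'}$ lifting $\theta$. These roots satisfy
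\[
\theta_i-\theta_j=\frac{\varepsilon}{r}\cdot\frac{\pi^*\sigma_{ij}}{\theta^{r-1}}.
\]
Modulo $\varepsilon$, they glue to a closed relative $n$-form $\theta_A$. Consider the exact sequence of holomorphic de Rham complexes
\[
0\longrightarrow\varepsilon\,\Omega_V^\bullet\longrightarrow\Omega^\bullet_{V_{A'}/A'}\longrightarrow\Omega^\bullet_{V_A/A}\longrightarrow0.
\]
Its connecting homomorphism sends the class of $\theta_A$ to $\pm\frac{\varepsilon}{r}\,\eta|_V$. By the Poincar\'e lemma, this sequence resolves the sequence of constant sheaves $0\to\C\varepsilon\to A'\to A\to0$. The latter splits as a sequence of sheaves of vector spaces, so the connecting homomorphism is zero.
\end{proof}

\begin{theorem}\label{thm:semiample}
Let $\phi:X\dashrightarrow X'$ be a $K$-equivalence of smooth projective varieties. If $K_X$ is semiample, then $\phi$ identifies deformations.
\end{theorem}

\begin{proof}
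Choose $r\geq2$ such that $|rK_X|$ is basepoint free. Since $p^*\omega_X=q^*\omega_{X'}$, the system $|rK_{X'}|$ has the same sections and is also basepoint free. By Bertini's theorem, $H^0(X,\omega_X^r)$ has a basis $s_0,\dots,s_l$ of sections with smooth divisors. They define morphisms $f:X\to\mathbb P^l$ and $f':X'\to\mathbb P^l$ with $f=f'\circ\phi$.

Over the chart $s_i\ne0$, the bundle $\omega_X^r$ is trivial. By Proposition \ref{prop:levine}, the coordinates $s_j/s_i$ of this chart lift to every deformation of $X$. Thus every deformation of $X$ preserves the base, and by Theorem \ref{thm:transfer} its restriction to $U$ extends to $X'$. The converse follows by exchanging $X$ and $X'$.
\end{proof}

\begin{example}
Let $\Sigma$ be a minimal surface of general type, and let $X=\Sigma^{[k]}$ be its Hilbert scheme of $k$ points. Then $K_X$ is semiample, and $\Kur(X)\cong\Kur(\Sigma)$ by a theorem of Fantechi \cite{Fan95}. Theorem \ref{thm:semiample} shows that every smooth minimal model birational to $X$ has the same infinitesimal deformations as $\Sigma$.

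A $(-2)$-curve $C\subset\Sigma$ gives a projective space $\operatorname{Sym}^kC\subset X$, which is the center of a Mukai flop. For $k=2$ it has codimension two, so the depth argument does not apply. The surfaces of \cite{Cat89} contain such curves and have everywhere non-reduced Kuranishi spaces.
\end{example}

\section{Kuranishi families}\label{sec:kuranishi}

We will use Artin's theorem \cite{Art68} in the following form. A formal section of a morphism of analytic germs agrees, to any prescribed order, with an analytic section.

\begin{theorem}\label{thm:kuranishi}
Under the hypotheses of Theorem \ref{thm:birational} or Theorem \ref{thm:semiample}, there is an isomorphism of analytic germs $\tau:\Kur(X)\to\Kur(X')$ with the following property. For $t$ near the base point, the fibers $X_t$ and $X'_{\tau(t)}$ are related by a crepant bimeromorphic map which is an isomorphism in codimension one.
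\end{theorem}

\begin{proof}
Factor $\phi$ over the common base as in Lemma \ref{lem:factor}. Let $T_i$ be the Kuranishi space of $X_i$, which exists by \cite{Gra74}, and put $T=T_0$. By GAGA, the Kuranishi family of $X$ defines a formal deformation of the variety $X$ over the completion $\widehat T$.

Apply Theorem \ref{thm:transfer} to each of the maps $X\dashrightarrow X_i$. We get formal deformations of all the $X_i$ over $\widehat T$, and they agree on a common open subset whose complement in each $X_i$ has codimension at least two. They are induced by formal maps $\hat\tau_i:\widehat T\to T_i$, where $\hat\tau_0$ is the natural map. Since $\phi$ identifies deformations, the formal deformation of $X'=X_N$ obtained in this way is miniversal. Hence $\hat\tau_N$ is an isomorphism onto $\widehat T_N$.

A contraction $h$ of compact complex spaces with $h_*\cO=\cO$ and $R^1h_*\cO=0$ extends to a morphism from the Kuranishi family of its source to a deformation of its target \cite[Proposition 11.4]{KM92}. So each $Z_i$ acquires one deformation over $T_i$ and another over $T_{i+1}$. Their pull-backs to $\widehat T$ are isomorphic by Lemma \ref{lem:hartogs}.

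Let
\[
I\longrightarrow T_0\times\dots\times T_N
\]
be the germ which parametrizes, for every $i$, an isomorphism between these two deformations of $Z_i$. It is a germ of a fiber product of relative Douady spaces \cite{Pou69}. We have constructed a formal section of $I\to T$. Choose an analytic section which agrees with it modulo the square of the maximal ideal, and let $\tau_i:T\to T_i$ be its components. Then $\tau=\tau_N$ differs from $\hat\tau_N$ by a surjective endomorphism of the Noetherian ring $\widehat\cO_T$. So $\tau$ is an isomorphism.

Over $t\in T$ we now have diagrams $X_{i,t}\to Z_{i,t}\leftarrow X_{i+1,t}$. The morphisms of families are isomorphisms near the locus where their central fibers are. By properness and the semicontinuity of fiber dimension, the morphisms in these diagrams are small and bimeromorphic for $t$ near the base point. The spaces involved are normal and Gorenstein, as these conditions are open. Hence the morphisms are crepant.
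\end{proof}

\section{Arbitrary $K$-equivalences}\label{sec:first-order}

At first order no common base is needed.

\begin{proposition}\label{prop:first-order}
Let $\phi:X\dashrightarrow X'$ be a $K$-equivalence of smooth projective varieties. The restriction maps from $H^1(X,T_X)$ and $H^1(X',T_{X'})$ to $H^1(U,T_U)$ are injective and have the same image.
\end{proposition}

\begin{proof}
Injectivity follows from Lemma \ref{lem:hartogs}. Put $n=\dim X$ and
\[
N=p^*\omega_X^{-1}=q^*\omega_{X'}^{-1},
\]
where the identification is the identity over $U$. Since $T_X=\Omega_X^{n-1}\otimes\omega_X^{-1}$, the pull-back of forms gives a map
\[
H^1(X,T_X)\longrightarrow H^1(Y,\Omega_Y^{n-1}\otimes N)=H^1(Y,T_Y\otimes\omega_Y\otimes N).
\]
The differential of $q$ maps the last group to
\[
H^1\big(Y,q^*(T_{X'}\otimes\omega_{X'}^{-1})\otimes\omega_Y\big)=H^1(X',T_{X'}),
\]
where we used $Rq_*\omega_Y=\omega_{X'}$. The composition commutes with restriction to $U$. Hence the image of $H^1(X,T_X)$ is contained in that of $H^1(X',T_{X'})$. The opposite inclusion follows by symmetry.
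\end{proof}

\end{document}
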